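# Random walk on long-range percolation at and above the critical exponent $s=d+2$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Add to $\mathbb Z^d$, $d\ge2$, each edge $\{x,y\}$ independently with probability about $\beta|x-y|^{-s}$. We determine the quenched scaling limit of simple random walk in the remaining range $d+2\le s\le 2d$. The limit is Brownian motion. The scaling is $\sqrt n$ for $s>d+2$, and $\sqrt{n\log n}$ for $s=d+2$, $d\ge3$. For $d=2$, $s=4$ it is $\sqrt{n(\log n)^\gamma}$, with the continuously varying exponent $\gamma=\pi^2\beta/(\pi^2\beta+2)$. In that case effective resistances grow like $(\log|z|)^{1-\gamma}$.

## 1. Introduction

Let $p:\mathbb Z^d\setminus\{0\}\to[0,1]$ be even, with $p(z)=1$ for $|z|=1$. Each edge $\{x,y\}$ is open ($\omega_{xy}=1$) independently with probability $p(y-x)$. Let $(Y_n)$ be simple random walk on the resulting graph, started at $0$, and let $\bar d=\sum_zp(z)$.

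### Previous results

Suppose $d\ge2$ and $p(z)\sim\beta|z|^{-s}$.

* For $d<s<d+2$ the walk has a stable limit, by Crawford and Sly [CS] and Berger and Tokushige [BT].
* For $s>2d$, Biskup, Chen, Kumagai and Wang [BCKW] proved a quenched invariance principle. They posed the range $d+2<s\le2d$ as their Problem 2.9. The annealed statement in that range is classical [DFGW].
* For $s=d+2$, to my knowledge, no scaling limit was known, even annealed. Can, Croydon and Kumagai [CCK] placed the annealed return probability between $cn^{-d/2}(\log n)^{-d/2-\varepsilon}$ and $Cn^{-d/2}$, and conjectured a logarithmic correction.
* For $d=2$, $s=4$, Berger [B] proved recurrence. Ding, Fan and Huang [DFH] point out the problem of the growth rate of the resistance at $s=2d$, and treat $d=1$.

Bou-Rabee and Dario [BD] and Chen, Gu and Wang [CGW] homogenized a different critical model, in which every edge is present with conductance comparable to $|x-y|^{-d-2}$. There only the mean conductance matters. For percolation, replacing conductances by their means gives the wrong constant when $d\ge3$ and the wrong scaling when $d=2$.

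### New results

We consider three cases, with $\beta\in(0,\infty)$.

* **(A)** $d\ge3$ and $\sum_zp(z)|z|^2<\infty$. Put $\gamma=0$.
* **(B)** $d\ge3$ and $p(z)\sim\beta|z|^{-d-2}$. Put $\gamma=1$.
* **(C)** $d=2$, $p$ is invariant under the lattice symmetries, and $p(z)=\beta|z|^{-4}+O(|z|^{-4-\delta})$ for some $\delta>0$. Put
$$\gamma=\frac{\pi^2\beta}{\pi^2\beta+2}.$$

**Theorem 1.** *In each case, for almost every $\omega$, the process*
$$\Big(Y_{\lfloor nt\rfloor}\big/\sqrt{n(\log n)^\gamma}\Big)_{t\ge0}$$
*converges in law, in the Skorokhod topology, to a Brownian motion with deterministic nondegenerate covariance. In case (C) the covariance is a multiple of the identity. In case (B) it equals*
$$\frac{\beta\kappa|\mathbb S^{d-1}|}{2d\,\bar d}\,\mathrm{Id},\qquad \kappa=\mathbb E\frac1{1+g+g'},$$
*where $g,g'$ are independent copies of the effective resistance from $0$ to infinity.*

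**Theorem 2.** *In case (C), the effective resistance satisfies, for $|z|\ge2$,*
$$\mathbb E R(0,z)\le C(\log|z|)^{1-\gamma},\qquad \mathbb E\frac1{1+R(0,z)}\le C(\log|z|)^{\gamma-1}.$$
*Thus $R(0,z)$ has order $(\log|z|)^{2/(\pi^2\beta+2)}$, in mean and in probability.*

Case (A) solves Problem 2.9 of [BCKW]. As in that problem, nearest-neighbour edges are open throughout. I do not treat infinite clusters without this assumption.

### Method

The starting point is the key idea of [BD]. At criticality the normalization diverges, so errors of small energy can be handled by crude estimates and nearest-neighbour paths, with no regularity theory. Here this lets us discard all edges whose length is within a polylogarithmic factor of the current scale. Precisely, in all three cases, for $N=e^k$ and fixed $m>0$,
$$\sum_{|z|>Nk^{-m}}p(z)\min(|z|,Nk^m)^2=o(k^\gamma),\qquad \sum_{|z|\le N}p(z)|z|^2\le Ck.\tag{1}$$
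The same divergence makes energies concentrate, even in the plane (Section 4).

To compute the normalization, we insert edges in order of length. A new edge acts with conductance $1/(1+R)$, where $R$ is the resistance between its endpoints. This is an exact form of the effective-medium reasoning used in physics (compare [KHK]). I also borrow massive correctors from [KV], the scale-by-scale viewpoint from [ABK], and the use of concentration along geometric scales from [BS].

## 2. Exact identities

A *submodel* has an even function $p'\le p$, with $p'=1$ on unit vectors. We couple all submodels as subgraphs of $\omega$ using i.i.d. uniform edge labels. This section applies to every submodel.

Let $X$ be the walk that crosses each open edge at rate one, with generator $L$. Write $P_x,E_x$ for its quenched law, and $\mathbf P,\mathbf E$ for its annealed law from $0$. Since $\bar d<\infty$, the walk does not explode, and the environment seen from it is stationary and ergodic [DFGW].

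Let $G_\lambda=(\lambda-L)^{-1}$, and let $T$ be an independent exponential time of rate $\lambda$. For bounded $f$, the function $\lambda G_\lambda f(x)=E_xf(X_T)$ is the only bounded solution of $(\lambda-L)u=\lambda f$. Put $\mathcal D(v)=\sum_{\{x,y\}}\omega_{xy}|v(x)-v(y)|^2$. Norms and inner products are those of $\ell^2(\mathbb Z^d)$. For finitely supported $\nu$,
$$\langle\nu,G_\lambda\nu\rangle=\sup_v\frac{|\langle\nu,v\rangle|^2}{\mathcal D(v)+\lambda\|v\|^2}.\tag{2}$$
For $\nu=\delta_z-\delta_0$ call this quantity $R_\lambda(0,z)$. It decreases when edges are added. As $\lambda\downarrow0$ it increases to the (wired) effective resistance $R(0,z)$.

**The symbol.** Write $\nabla_zu=u(z)-u(0)$ and
$$\mathcal E(u)=\tfrac12\sum_z\mathbb E\big[\omega_{0z}|\nabla_zu|^2\big].$$
A *wave* of frequency $\xi$ is a function $e^{i\xi\cdot x}\psi(x)$, where $\psi$ is a bounded stationary field. By stationarity, the wave $U=G_\lambda e^{i\xi\cdot x}$ satisfies
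$$\mathcal E(U,v)+\lambda\mathbb E[U(0)\bar v(0)]=\mathbb E\bar v(0)$$
for all waves $v$ of frequency $\xi$. Cauchy–Schwarz then gives
$$\mathbf Ee^{i\xi\cdot X_T}=\frac{\lambda}{\lambda+\Sigma(\lambda,\xi)},\qquad \Sigma(\lambda,\xi):=\min_{\mathbb Eu(0)=1}\{\mathcal E(u)+\lambda\operatorname{Var}u(0)\}.\tag{3}$$
The minimum is over waves, and is attained at $u=U/\mathbb EU(0)$. So $\Sigma$ increases when edges are added. By Fourier inversion,
$$\mathbb ER_\lambda(0,z)=\int_{[-\pi,\pi]^d}\frac{2(1-\cos\xi\cdot z)}{\lambda+\Sigma(\lambda,\xi)}\frac{d\xi}{(2\pi)^d}.\tag{4}$$
Nearest-neighbour edges alone give $\Sigma\ge4|\xi|^2/\pi^2$ on $[-\pi,\pi]^d$.

**The conductivity.** In a submodel of finite range, put $h(x)=E_xX_T=x+\phi(x)$. The field $\phi$ is bounded and stationary. It is centred because $\mathbb EG_\lambda(0,\cdot)$ is even. Since $Lh=\lambda\phi$, the field $\zeta\cdot\phi$ is the minimizer among stationary fields in
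$$S(\lambda,\zeta):=\min_\varphi\{\mathcal E(\zeta\cdot x+\varphi)+\lambda\mathbb E\varphi(0)^2\}.\tag{5}$$
This is a quadratic form in $\zeta$, with $|\zeta|^2\le S\le\frac12\sum_zp'(z)(\zeta\cdot z)^2$. For fixed $\lambda$ and $x$, the minimizing wave equals $1+i\xi\cdot h(x)+O(|\xi|^2)$, uniformly in $\omega$. Hence $t^{-2}\Sigma(\lambda,t\zeta)\to S(\lambda,\zeta)$ as $t\to0$. Telescoping along a nearest-neighbour path gives
$$\mathbb E|\nabla_zh|^2\le d|z|^2\mathcal E(h).\tag{6}$$

Fix $z$ and put $q=p'(z)$. The superscript $+$ or $-$ means that $\{0,z\}$ is forced open or closed, with deterministic normalizations unchanged. Put $R^-=R^-_\lambda(0,z)$.

**Lemma 3.** *Let $w$ be the minimizing wave or, in finite range, $h$. Put $w_0=\mathbb Ew$.*

*(i) For $|z|>1$, we have $\nabla_zw^+=\nabla_zw^-/(1+R^-)$ and $\sup_x|w^+(x)-w^-(x)|\le|\nabla_zw^-|$.*

*(ii) If $|\nabla_zw_0|\le a$, then*
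$$\mathbb P\Big(\omega_{0z}=1,\ \max_{x\in\{0,z\}}|w(x)-w_0(x)|>4a\Big)\le4q\,\mathbb P\big(|w(0)-w_0(0)|>a\big).$$

*(iii) In finite range, vary $q=p'(z)=p'(-z)$, where $|z|>1$. Then*
$$\partial_q\Sigma=\mathbb E\frac{|\nabla_zu^-|^2}{1+R^-},\qquad \partial_qS=\mathbb E\frac{(\zeta\cdot\nabla_zh^-)^2}{1+R^-},\tag{7}$$
$$\partial_q\Sigma\ge\frac{2(1-\cos\xi\cdot z)}{1+\mathbb ER^-}.\tag{8}$$

*Proof.* (i) With $b=\delta_z-\delta_0$, opening the edge adds $bb^{\mathsf T}$ to $-L$. Therefore
$$w^+=w^--\frac{\nabla_zw^-}{1+R^-}\,G^-_\lambda b.$$
By the maximum principle, $G^-_\lambda b$ has a nonnegative maximum at $z$ and a nonpositive minimum at $0$. These differ by $R^-$, so $|G_\lambda^-b|\le R^-$.

(ii) For $q\ge\frac12$ use a union bound. Let $q<\frac12$. By (i), the event forces $|w^--w_0|>a$ at $0$ or at $z$. This last event is independent of $\omega_{0z}$, and $w^-=w$ when $\omega_{0z}=0$. So its probability is at most $4\mathbb P(|w(0)-w_0(0)|>a)$.

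(iii) In finite range, $G_\lambda$ decays exponentially, uniformly in $\omega$. So the influences of edges on $U(0)$ are uniformly summable, and Russo's formula applies. Translating the edge $\{x,x+z\}$ to $\{0,z\}$ gives
$$\partial_q\mathbb EU(0)=-\mathbb E\Big[\frac{\nabla_zU^-}{1+R^-}\sum_xe^{i\xi\cdot x}(G^-_\lambda b)(-x)\Big]=-\mathbb E\frac{|\nabla_zU^-|^2}{1+R^-}.$$
Since $\mathbb EU(0)=1/(\lambda+\Sigma)$, this is the first formula. For the second, integrate in $q$ and let $\xi\to0$. Finally, (i) gives
$$|e^{i\xi\cdot z}-1|=|\mathbb E\nabla_zu|\le\mathbb E|\nabla_zu^-|,$$
and Cauchy–Schwarz yields (8). ∎

*Inserting edges* will mean raising $p'(\pm z)$ from $0$ to $p(z)$, one pair $\pm z$ at a time, in order of increasing length.

## 3. Growth of the conductivity

For integers $k\ge5$ let $\mu_k=k^{10}e^{-2k}$, a decreasing sequence. Let $S_k,h_k,\phi_k$ be the objects above for $\lambda=\mu_k$ and the submodel of edges of length at most $e^k$. By (1) and (5),
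$$|\zeta|^2\le S_k(\zeta)\le Ck|\zeta|^2,\qquad \mathbb E|\phi_k(0)|^2\le Ce^{2k}k^{-9}.\tag{9}$$
In the full model, the wave $v=e^{i\xi\cdot h_k}$ therefore satisfies
$$\mathcal E(v)\le S_k(\xi)+2\sum_{|z|>e^k}p(z),\qquad \mathbb E|v(0)-1|^2\le C|\xi|^2e^{2k}k^{-9}.\tag{10}$$

Insert the edges with $e^k<|z|\le e^{k+1}$, keeping the mass $\mu_k$. The bound (9) on $\phi$ holds in each intermediate submodel. For large $k$ we have $p(z)\le\frac12$, so $\mathbb E|\nabla_zh^--z|^2\le C|z|^2k^{-9}$. Lowering the mass afterwards only lowers $S$. Thus (7) gives, for large $k$,
$$S_{k+1}(\zeta)-S_k(\zeta)\le\frac12\sum_{e^k<|z|\le e^{k+1}}p(z)\Big[(\zeta\cdot z)^2\,\mathbb E\frac1{1+R_{\mu_k}(0,z)}+\frac{C|\zeta|^2|z|^2}{k^4}\Big],\tag{11}$$
where $R_{\mu_k}$ refers to the full model.

**Proposition 4.** *The forms $k^{-\gamma}S_k$ converge to a positive definite form $Q$. In case (C), $Q$ is isotropic. In case (B), $Q(\zeta)=\beta\kappa|\mathbb S^{d-1}||\zeta|^2/(2d)$.*

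In case (A), the right side of (11) is summable and $S_k(\zeta)\ge|\zeta|^2$, which proves the proposition. We turn to the other two cases.

### 3.1. Case (C)

By symmetry, $S_k(\zeta)=S_k(e_1)|\zeta|^2$. For bounded $H$ and $|z|\ge1$,
$$\int_{|\xi|\le5}\frac{2(1-\cos\xi\cdot z)}{|\xi|^2}H(|\xi|)\frac{d\xi}{4\pi^2}=\frac1\pi\int_{1/|z|}^1H(t)\frac{dt}t+O(\|H\|_\infty).\tag{12}$$
Indeed, the left side is $\pi^{-1}\int_0^5(1-J_0(t|z|))H(t)\,dt/t$. The Bessel function satisfies $|1-J_0(x)|\le x^2$ and $|J_0(x)|\le Cx^{-1/2}$.

**Lemma 5.** *For all $\lambda>0$, $\xi\in[-\pi,\pi]^2\setminus\{0\}$ and $|z|\ge2$,*
$$\Sigma(\lambda,\xi)\ge c|\xi|^2\big(1+\log_+|\xi|^{-1}\big)^\gamma,\qquad \mathbb ER_\lambda(0,z)\le C(\log|z|)^{1-\gamma}.$$

*Proof.* Let $r_0$ be a large constant, and solve
$$a'=\frac{\pi\beta}{2r},\qquad r'=\frac1{\pi a},\qquad a(0)=\tfrac15,\quad r(0)=r_0.$$
Then $(ar)'=\pi\beta/2+1/\pi$ and $a'/a=\gamma\,(ar)'/(ar)$. So $a(l)\asymp(1+l)^\gamma$ and $r(l)\asymp(1+l)^{1-\gamma}$.

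We prove by induction on $|z|>1$ that, in the submodel of edges strictly shorter than $|z|$,
$$1+\mathbb ER_\lambda(0,z)\le r(\log|z|).\tag{13}$$
Insert the edges of this submodel. By (8), monotonicity of resistance and the induction hypothesis, its symbol satisfies
$$\Sigma(\lambda,\xi)\ge\frac4{\pi^2}|\xi|^2+\sum_{1<|y|<|z|}p(y)\frac{1-\cos\xi\cdot y}{r(\log|y|)}.$$
Put $l=\min(\log|z|,\log_+|\xi|^{-1})$. Keep only $|y|<e^l$, and use $1-\cos t\ge t^2/2-t^4/24$. The quartic terms total at most $C|\xi|^2/r_0$. For all $t\ge0$,
$$\tfrac12\sum_{1<|y|<e^t}p(y)(\xi\cdot y)^2=\big(\tfrac{\pi\beta}2t+O(1)\big)|\xi|^2.$$
Since $1/r$ decreases, partial summation gives
$$\Sigma(\lambda,\xi)\ge|\xi|^2\Big(\frac4{\pi^2}+a(l)-\frac15-\frac C{r_0}\Big)\ge|\xi|^2a(l).$$
Here $C$ does not depend on $r_0$, and we take $r_0\ge5C$. By (4) and (12),
$$\mathbb ER_\lambda(0,z)\le\int_0^{\log|z|}\frac{dl}{\pi a(l)}+C_1=r(\log|z|)-r_0+C_1,$$
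with $C_1$ absolute. Taking also $r_0\ge C_1+1$ proves (13). Both bounds pass to the full model by monotonicity. ∎

We now prove a matching recursion in the other direction. For $j\ge5$ and $e^{-j-1}<|\xi|\le e^{-j}$, put $v_\xi=e^{i\xi\cdot h_j}$. Put $\sigma_j=S_j(e_1)+C_0$. By (10), for a large constant $C_0$,
$$\mathcal E(v_\xi)+e^{-2j}\le\sigma_j|\xi|^2,\qquad \mathbb E|v_\xi(0)-1|^2\le Cj^{-9}.$$
Test (3) with $v_\xi/\mathbb Ev_\xi(0)$ and let $\lambda\downarrow0$. Lemma 5 and (9) give $cj^\gamma\le\sigma_j\le Cj$. Define
$$\rho_k=1+\frac1\pi\sum_{5\le j<k}\frac1{\sigma_j}.$$
Then $\rho_k\to\infty$ and $\rho_k\le Ck^{1-\gamma}$.

**Lemma 6.** *For large $k$ and $|z|\ge e^k$,*
$$\mathbb E\frac1{1+R_{\mu_k}(0,z)}\le\frac1{\rho_k}+\frac C{\rho_k^2}.$$

*Proof.* By (2), every $f$ satisfies
$$\frac1{1+R_{\mu_k}(0,z)}\le\mathcal D(f)+\mu_k\|f\|^2+|1-\nabla_zf|^2.$$
Let $H=1/\sigma_j$ on $(e^{-j-1},e^{-j}]$ for $5\le j\le k-5\log k$, and $H=0$ elsewhere. For these $j$ we have $\mu_k\le e^{-2j}$. Let $I$ be the left side of (12). The omitted values of $j$ contribute $O(k^{-\gamma}\log k)$ to $\rho_k$, so $I=\rho_k+O(1)$. Take
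$$f(x)=\int F(\xi)v_\xi(x)\frac{d\xi}{4\pi^2},\qquad F(\xi)=\frac{(e^{-i\xi\cdot z}-1)H(|\xi|)}{I|\xi|^2}.$$
Use stationarity in each summand, and then Parseval's identity in $x$:
$$\mathbb E\big[\mathcal D(f)+\mu_k\|f\|^2\big]=\int|F(\xi)|^2\big(\mathcal E(v_\xi)+\mu_k\big)\frac{d\xi}{4\pi^2}\le\frac1I.$$
Replacing $v_\xi$ by $e^{i\xi\cdot x}$ would give $\nabla_zf=1$. So Minkowski's inequality gives
$$\big(\mathbb E|1-\nabla_zf|^2\big)^{1/2}\le\frac CI\sum_jj^{-9/2}\le\frac CI.\qquad∎$$

We have $\frac12\sum_{e^k<|z|\le e^{k+1}}p(z)z_1^2=\pi\beta/2+O(e^{-ck})$. So (11) and Lemma 6 give
$$\sigma_{k+1}-\sigma_k\le\frac{\pi\beta}{2\rho_k}+\frac C{\rho_k^2},\qquad \rho_{k+1}-\rho_k=\frac1{\pi\sigma_k}\le1.$$
Put $\theta=\pi^2\beta/2$, so that $\gamma=\theta/(1+\theta)$. Dividing the first inequality by $\sigma_k$ yields
$$\log\frac{\sigma_{k+1}}{\sigma_k}\le\theta\log\frac{\rho_{k+1}}{\rho_k}+C\frac{\rho_{k+1}-\rho_k}{\rho_k^2}.$$
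The last term is summable. Hence $\sigma_k\rho_k^{-\theta}$ converges to some $\Lambda\in[0,\infty)$, and
$$\rho_{k+1}^{1+\theta}-\rho_k^{1+\theta}\longrightarrow\frac{1+\theta}{\pi\Lambda}\in(0,\infty].$$
The bound $\rho_k^{1+\theta}\le Ck$ forces $\Lambda>0$. Therefore $\rho_k/k^{1-\gamma}$ and $\sigma_k/k^\gamma$ have positive finite limits. This proves Proposition 4 in case (C).

**Theorem 2** follows from Lemma 5 as $\lambda\downarrow0$, and from Lemma 6 with $k=\lfloor\log|z|\rfloor$. ∎

### 3.2. Case (B)

*Upper bound.* Fix $\lambda>0$. For large $k$,
$$R_{\mu_k}(0,z)\ge G_\lambda(0,0)+G_\lambda(z,z)-2G_\lambda(0,z).$$
As $|z|\to\infty$, the last term tends to zero in mean. The first two are asymptotically independent, because a product measure is mixing. Letting $\lambda\downarrow0$, we see that the expectation in (11) is at most $\kappa+o(1)$. Hence $\limsup S_k/k\le Q$, with $Q$ as stated.

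*Lower bound.* Let $g_K$ be the resistance from $0$ to infinity using only edges of length at most $K$. These variables are bounded by the corresponding resistance in $\mathbb Z^d$.

We claim $g_K\downarrow g$. Choose finitely supported $v_K$ with values in $[0,1]$, with $v_K(0)=1$ and truncated energy at most $1/g_K+1/K\le 1/g+1$. The Sobolev inequality on $\mathbb Z^d$ bounds them in $\ell^{2d/(d-2)}$. A pointwise subsequential limit $v$ thus vanishes at infinity, and $\mathcal D(v)\le\lim1/g_K$ by Fatou's lemma. The finitely supported functions $(v-\eta)_+/(1-\eta)$, with $\eta\downarrow0$, show that $1/g\le\lim1/g_K$. This proves the claim.

Given $\varepsilon>0$, choose $K$ with $\mathbb E|g_K-g|\le\varepsilon$. Choose $\tilde g\ge0$, depending on finitely many edges, with $\mathbb E|\tilde g-g_K|\le\varepsilon$. Write $g_K(z),\tilde g(z)$ for the translates, and put $V=1/(1+\tilde g(0)+\tilde g(z))$.

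Consider any stage of the insertion of $\pm z$. The following estimates hold for large $|z|$, uniformly in the stage and in $\lambda$. First, $R^-\le g_K(0)+g_K(z)$, so
$$\mathbb E[V^2(1+R^-)]\le\mathbb EV+2\varepsilon,\qquad \mathbb EV\ge\kappa-4\varepsilon.$$

Second, $\mathbb E[V\nabla_zh^-]=z\,\mathbb EV+o(|z|)$. To see this, note that $\mathcal E(h)\le C\log|z|$. The variable $V$ depends on a bounded number of edges $\{x,y\}$ of bounded length. Let $\mathcal F$ be the σ-field they generate. The Efron–Stein inequality, Lemma 3(i) and (6) give
$$\operatorname{Var}\mathbb E[\nabla_zh\mid\mathcal F]\le4\sum_{\{x,y\}}\mathbb E|h(x)-h(y)|^2\le C_\varepsilon\log|z|.$$
Also $\mathbb E\nabla_zh=z$, and Lemma 3(i) and (6) give $\mathbb E|\nabla_zh-\nabla_zh^-|\le Cp(z)|z|\sqrt{\log|z|}$. This proves the second estimate.

Now apply $x^2/y\ge2tx-t^2y$ in (7), with $t=V\,\zeta\cdot z$:
$$\partial_qS\ge(\kappa-6\varepsilon)(\zeta\cdot z)^2-o(|z|^2).$$
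Integrating over all insertions and letting $\varepsilon\downarrow0$ gives $\liminf S_k/k\ge Q$. This completes the proof of Proposition 4. ∎

## 4. Concentration

From now on we work in the full model and treat all three cases together. Fix $\alpha>0$ and put
$$N=e^k,\qquad t_k=N^2k^{-\gamma},\qquad \lambda=\alpha/t_k.$$
Limits are taken as the integer $k$ tends to infinity. By (1), (3), (10) and Proposition 4,
$$\limsup\, t_k\Sigma(\lambda,\zeta/N)\le Q(\zeta).\tag{14}$$
So the characteristic functions of $X_T/N$ under $\mathbf P$ have lower limit at least $\alpha/(\alpha+Q)$. By Lévy's truncation inequality, these laws are tight.

We use the following inequality of Maurer ([M, Theorem 13], restated in [MP]). Let $Z$ be a function of finitely many independent variables, and let $Z_e$ be its infimum over variable $e$. Suppose $Z-Z_e\le1$ and $\sum_e(Z-Z_e)^2\le aZ$, with $a\ge1$. Then
$$\mathbb P(Z<\mathbb EZ-t)\le e^{-t^2/(2a\mathbb EZ)},\qquad \mathbb P(Z>\mathbb EZ+t)\le e^{-t^2/(2a\mathbb EZ+at)}.$$

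Let $f:\mathbb R^d\to[0,1]$ be continuous with compact support. Put $f_N=f(\cdot/N)$ and
$$\mathcal J(v)=\mathcal D(v)+\lambda\|v-f_N\|^2.$$

**Lemma 7.** *Let $\mathcal K\subset[0,1]^{\mathbb Z^d}$ be a deterministic convex set that is closed in the product topology and contains a finitely supported function. Then $Z=\min_{\mathcal K}\mathcal J$ satisfies*
$$\mathbb P\big(|\sqrt Z-\sqrt{\mathbb EZ}|>t\big)\le2e^{-t^2/8}.$$

*Proof.* The finitely supported function shows that $\mathbb EZ<\infty$. By compactness and lower semicontinuity, $Z$ is the increasing limit of the minima in which $\mathcal D$ includes only finitely many edges. It suffices to treat these.

Let $v$ be the minimizer and $e$ an open edge, with increment $\nabla_ev$. Let $v'$ minimize the convex functional $\mathcal J'$ obtained by deleting $e$. Comparing $v$ with $v+t(v'-v)$ and letting $t\downarrow0$ gives
$$\mathcal J'(v)-\mathcal J'(v')\le2\nabla_ev\,(\nabla_ev'-\nabla_ev).$$
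Hence
$$Z-Z_e\le2\nabla_ev\,\nabla_ev'-(\nabla_ev)^2\le\min(1,2|\nabla_ev|).$$
Closed edges have $Z_e=Z$. So Maurer's inequality applies with $a=4$, and rearranging it gives the claim. ∎

Let $B$ be an open ball centred at $0$, or $\mathbb R^d$. Let $\tau$ be the exit time from $NB$, and put
$$u_B(x)=E_x[f_N(X_T);\,T<\tau].$$
This function minimizes $\mathcal J$ among all functions vanishing off $NB$. Indeed, the minimizer takes values in $[0,1]$ by truncation, and it solves the same equation. The minimum is
$$Z_B=\lambda\langle f_N,f_N-u_B\rangle\le M:=Ck^\gamma N^{d-2}.\tag{15}$$

**Proposition 8.** *Fix $\alpha,f,B$ and $\varepsilon>0$. For large $k$ there is a deterministic point $x_k$, with $|x_k|\le N/k$, such that*
$$\mathbb P\big(|u_B(x_k)-\mathbb Eu_B(x_k)|>\varepsilon\big)\le k^{-2}.$$

*Proof.* *Step 1: averaging.* Let $\ell=\lfloor Nk^{-d-2}\rfloor$, and let $\nu_x$ be the uniform probability on $x+\{0,\dots,\ell-1\}^d$. Nearest-neighbour paths give
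$$\sum_x|u_B(x)-\langle\nu_x,u_B\rangle|^2\le C\ell^2M.$$
So some $x_k$ with $|x_k|\le N/k$ satisfies, with $\nu=\nu_{x_k}$,
$$\mathbb E|u_B(x_k)-\langle\nu,u_B\rangle|^2\le Ck^{-5}.\tag{16}$$

*Step 2: the cost of changing the average.* Put
$$\Gamma=\mathbb E\langle\nu,G_\lambda\nu\rangle=\int_{[-\pi,\pi]^d}\frac{|\hat\nu(\xi)|^2}{\lambda+\Sigma(\lambda,\xi)}\frac{d\xi}{(2\pi)^d}.$$
Use $|\hat\nu|\le1$ on $|\xi|\le1/\ell$, and $\|\nu\|^2=\ell^{-d}$ on the complement. For $d\ge3$, the bound $\Sigma\ge c|\xi|^2$ gives $\Gamma\le C\ell^{2-d}$. For $d=2$, Lemma 5 gives $\Gamma\le Ck^{-\gamma}\log k$. In either case, for some $c>0$ and all large $k$,
$$\sqrt{M+\varepsilon^2/(4\Gamma)}-\sqrt M\ge k^c.\tag{17}$$
In the plane this step uses $\gamma>0$.

*Step 3: comparing two minima.* Let $y$ be a median of $\langle\nu,u_B\rangle$. Let $Z'$ be the minimum of $\mathcal J$ over $[0,1]$-valued $v$ that vanish off $NB$ and satisfy $\langle\nu,v\rangle\ge y+\varepsilon$. If there is no such $v$, then $\langle\nu,u_B\rangle<y+\varepsilon$ surely. Otherwise Lemma 7 applies to both $Z_B$ and $Z'$. By (2), for $v$ vanishing off $NB$,
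$$\mathcal J(v)-Z_B=\mathcal D(v-u_B)+\lambda\|v-u_B\|^2\ge\frac{\langle\nu,v-u_B\rangle^2}{\langle\nu,G_\lambda\nu\rangle}.$$
With probability at least $\frac14$, both $\langle\nu,u_B\rangle\le y$ and $\langle\nu,G_\lambda\nu\rangle\le4\Gamma$. On that event, (17) gives $\sqrt{Z'}-\sqrt{Z_B}\ge k^c$.

By Lemma 7, this difference is within $k^c/3$ of a deterministic number, except with probability $4\exp(-k^{2c}/288)$. That number must therefore be at least $2k^c/3$. So outside the exceptional event $Z'>Z_B$, which forces $\langle\nu,u_B\rangle<y+\varepsilon$.

The constraint $\langle\nu,v\rangle\le y-\varepsilon$ is treated identically. With (16), we get $|u_B(x_k)-y|\le2\varepsilon$ except with probability $O(k^{-5})$. Since $0\le u_B\le1$, its mean is within $3\varepsilon$ of $y$ for large $k$. Replace $\varepsilon$ by $\varepsilon/5$. ∎

Take $B=\mathbb R^d$, translate $x_k$ to the origin, and use uniform continuity of $f$. This gives
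$$\mathbb P\big(|E_0f(X_T/N)-\mathbf Ef(X_T/N)|>\varepsilon\big)=O(k^{-2}).\tag{18}$$
The bound extends to all bounded continuous $f$. Indeed, by tightness choose a cutoff $\eta$ with $\mathbf E(1-\eta)(X_T/N)$ uniformly small, and apply (18) to $\eta$ and, by linearity, to $f\eta$.

## 5. Identification of the limit

**Proposition 9.** $t_k\Sigma(\lambda,\zeta/N)\to Q(\zeta)$.

*Proof.* By (14), only the lower bound is needed. We use the phase of the minimizing wave as a competitor in (5), at a slightly larger scale.

Put $\xi=\zeta/N$, and let $u=e^{i\xi\cdot x}\psi$ be the minimizing wave. Then $\psi(0)=E_0e^{i\xi\cdot X_T}/\mathbf Ee^{i\xi\cdot X_T}$. By (14) the denominator is bounded below, so $|\psi|\le C$. Fix a small $\varepsilon>0$. By (18), $\mathbb P(|\psi(0)-1|>\varepsilon)=O(k^{-2})$.

Let $\Pi$ be the nearest-point projection onto the disc $\{|w-1|\le4\varepsilon\}$. Put
$$\varphi=\arg\Pi(\psi),\qquad \Theta_z=\xi\cdot z+\nabla_z\varphi.$$
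The map $\arg\circ\Pi$ is $(1+C\varepsilon)$-Lipschitz, and $|\nabla_z\psi|\le|\nabla_zu|+C|z|/N$. So for every $z$,
$$\Theta_z^2\le(1+C\varepsilon)|\nabla_zu|^2+C_\varepsilon|z|^2/N^2.\tag{19}$$
Suppose that $|z|\le N/k$ and that $\psi(0),\psi(z)$ both lie in the disc. Then $\Theta_z=O(\varepsilon)$ is the angle between $u(0)$ and $u(z)$, whose moduli are at least $1-4\varepsilon$. In that case (19) holds without its last term. By Lemma 3(ii), an edge with $|z|\le N/k$ is open and fails this condition with probability $O(k^{-2})p(z)$.

Let $k'=k+\lceil6\log k\rceil$, so that $\mu_{k'}=o(N^{-2})$. Testing (5) with $\varphi$ and using (1), we get
$$S_{k'}(\xi)\le(1+C\varepsilon)\mathcal E(u)+C_\varepsilon N^{-2}\big(k^{-1}+o(k^\gamma)\big)+\mu_{k'}.$$
Now $\mathcal E(u)\le\Sigma(\lambda,\xi)$, and $t_kS_{k'}(\xi)\to Q(\zeta)$ by Proposition 4. Let $k\to\infty$ and then $\varepsilon\downarrow0$. ∎

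Let $W$ be the Brownian motion with $Ee^{i\zeta\cdot W_t}=e^{-tQ(\zeta)}$, and let $T'$ be an independent exponential time of rate $\alpha$. By (3) and Proposition 9, $X_T/N$ converges in annealed law to $W_{T'}$. With (18), for bounded continuous $f$,
$$\mathbb P\big(|E_0f(X_T/N)-Ef(W_{T'})|>\varepsilon\big)=O(k^{-2}).\tag{20}$$

## 6. Exit times

**Lemma 10.** *For $f\in C_c^\infty(\mathbb R^d)$ there are random functions $v$, supported within distance $CN/k$ of $N\operatorname{supp}f$, such that $|v-f_N|\le C/k$ and*
$$\limsup\, t_kN^{-d}\,\mathbb E\mathcal D(v)\le\int Q(\nabla f).$$

*Proof.* Truncate each coordinate of $\phi_k$ at $\pm4N/k$ to obtain $\tilde\phi$. Put $\tilde h=x+\tilde\phi$, and write $h=h_k$. Let $\mathcal E_k$ be the energy of the edges of length at most $N$.

For each coordinate $i$, the increment $\nabla_z\tilde h^i$ is a convex combination of $\nabla_zh^i$ and $z_i$. It equals $\nabla_zh^i$ unless truncation occurs at an endpoint. By Lemma 3(ii) and (9), an edge with $|z|\le N/k$ is open and has a truncated endpoint with probability at most $Ck^{-7}p(z)$. Hence, by (1),
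$$\mathcal E_k(\tilde h^i)+\mu_k\mathbb E\tilde\phi^i(0)^2\le S_k(e_i)+o(k^\gamma).$$
Since $\phi_k^i$ minimizes this quadratic functional, $\mathcal E_k(\tilde h^i-h^i)=o(k^\gamma)$. Therefore
$$\mathcal E_k(\zeta\cdot\tilde h)\le k^\gamma\big(Q(\zeta)+o(1)|\zeta|^2\big).$$

Take $v=f(\tilde h/N)$. For $|z|\le N/k$,
$$v(x+z)-v(x)=N^{-1}\big(\nabla f(x/N)+O(1/k)\big)\cdot\big(\tilde h(x+z)-\tilde h(x)\big),$$
and this vanishes unless $|x|\le CN$. These edges contribute at most $k^\gamma N^{d-2}(\int Q(\nabla f)+o(1))$ to $\mathbb E\mathcal D(v)$. On longer edges the increment is at most $C\min(|z|/N,1)$. By (1), they contribute $o(k^\gamma N^{d-2})$. ∎

**Proposition 11.** *For each $\varepsilon>0$ there is $C_\varepsilon$, independent of $\alpha$, such that for large $k$, with $\mathbb P$-probability at least $1-k^{-2}$,*
$$P_0\Big(\sup_{t\le t_k/\alpha}|X_t|\ge4\varepsilon N\Big)\le C_\varepsilon\alpha^{-2}.$$

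*Proof.* Let $B$ have radius $\varepsilon$. Choose $f\in C_c^\infty(B)$ with $0\le f\le1$ and $f=1$ on $B/2$. Write $u=u_{\mathbb R^d}$, and let $\hat f$ be the unitary Fourier transform. Lemma 10 and the annealed convergence of $X_T/N$ give, respectively,
$$\limsup\, t_kN^{-d}\mathbb EZ_B\le\int Q|\hat f|^2,\qquad t_kN^{-d}\mathbb EZ_{\mathbb R^d}\to\int\frac{\alpha Q}{\alpha+Q}|\hat f|^2.$$
Subtracting and using (15),
$$\limsup N^{-d}\,\mathbb E\langle f_N,u-u_B\rangle\le\alpha^{-2}\int Q^2|\hat f|^2.$$
Here $u-u_B\ge0$. For $x\in NB/4$, the fourth moment of $W_{T'}$ gives
$$\mathbb E[1-u(x)]\le\mathbf P(|X_T|\ge\varepsilon N/4)\le C_\varepsilon\alpha^{-2}+o(1).$$
Moreover $1-u_B(x)\ge P_x(\sup_{t\le T}|X_t-x|\ge2\varepsilon N)$. Averaging over $x\in NB/4$ yields
$$\limsup\mathbf P\Big(\sup_{t\le T}|X_t|\ge2\varepsilon N\Big)\le C_\varepsilon\alpha^{-2}.$$

Now apply Proposition 8 to the ball $3B$, with a new $f$ equal to $1$ on $3B$ and with tolerance $\alpha^{-2}$. Then $1-u_{3B}(x_k)$ is the probability of exiting $3NB$ by time $T$. Its mean is at most the annealed probability just bounded. It is also at least $P_{x_k}(\sup_{t\le T}|X_t-x_k|\ge4\varepsilon N)$. Translate $x_k$ to the origin, and use that $T\ge t_k/\alpha$ with probability $1/e$, independently of the walk. ∎

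## 7. Proof of Theorem 1

Put $X^k_t=X_{tt_k}/N$. Suppose that $\mathcal B_k$ are sets of environments with $\sum_k\mathbb P(\mathcal B_k)<\infty$. Fix $t$, and consider the quenched probability that the environment seen from $X_{tt_k}$ lies in $\mathcal B_k$. By stationarity its mean is $\mathbb P(\mathcal B_k)$, so it tends to zero almost surely.

Apply this to the exceptional sets of (20) and Proposition 11. We use all rational $t,\alpha,\varepsilon$ and a countable dense set of $f\in C_c(\mathbb R^d)$. Fix $\omega$ in the resulting event of full probability.

*Tightness.* Let $\alpha$ and $K$ be positive integers. Divide $[0,K]$ into $K\alpha$ intervals of length $1/\alpha$. By the Markov property and Proposition 11,
$$\limsup_k P_0\big(X^k\text{ oscillates by more than }8\varepsilon\text{ on one of these intervals}\big)\le KC_\varepsilon/\alpha.$$
Letting $\alpha\to\infty$ shows that $(X^k)$ is tight and that its limit points are continuous.

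*Identification.* Let $\widetilde X$ be a limit point. Let $\Phi$ be a bounded continuous functional of the path up to a rational time $t$. The Markov property and (20) give
$$\int_0^\infty\alpha e^{-\alpha r}E\big[\Phi\,f(\widetilde X_{t+r}-\widetilde X_t)\big]\,dr=E[\Phi]\int_0^\infty\alpha e^{-\alpha r}Ef(W_r)\,dr.$$
By uniqueness of Laplace transforms and continuity, $\widetilde X$ has independent increments distributed as those of $W$. So $X^k$ converges in law to $W$ under $P_0$.

*All scales.* For large $n$, choose $k$ with $t_k\le n<t_{k+1}$. The ratios $n/t_k$ are bounded. So Brownian scaling, applied along subsequences, shows that $X_{nt}/(N\sqrt{n/t_k})$ converges in law to $W$. Moreover,
$$N^2n/t_k=nk^\gamma\sim2^{-\gamma}n(\log n)^\gamma.$$

*Discrete time.* The walk $Y$ is the jump chain of $X$. By the ergodic theorem, the $n$-th jump occurs at time $(1+o(1))n/\bar d$ almost surely. Hence $Y_{\lfloor nt\rfloor}/\sqrt{n(\log n)^\gamma}$ converges to the Brownian motion whose variance at time $1$ in direction $\zeta$ is $2^{1-\gamma}Q(\zeta)/\bar d$. Proposition 4 gives the stated covariances. ∎
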